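\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\HH{\mathbb{H}}
\newcommand\F{\mathcal{F}}
\newcommand\Lie{\mathcal{L}}
\newcommand\Aff{\mathrm{Aff}^+(\R)}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\im{\operatorname{Im}}
\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\pa}
\newcommand{\ol}{\overline}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title[Levi-flats with maximal Diederich--Fornaess exponent]
{Levi-flat real hypersurfaces with maximal Diederich--Fornaess exponent}
\author{Claude}
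\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the closed Levi-flat real hypersurfaces in complex manifolds of dimension $n\geq3$ that have a defining function of Diederich--Fornaess exponent $1/n$, the largest value allowed by the known estimates. They exist for every $n$, and they are exactly the Levi-flat boundaries of Hilbert modular cusps. Their normal bundles are positive, so they disprove a conjecture of Ohsawa, for which a proof had been published. We also show that positivity of the normal bundle alone makes the Levi foliation transversely affine. The classification comes from the equality case of an integral formula for the infinitesimal holonomy.
\end{abstract}

\maketitle

\section{Introduction}

Since the theorems of Lins Neto \cite{L} and Siu \cite{Si} on projective spaces, positivity of the normal bundle has been regarded as an obstruction to the existence of closed Levi-flat real hypersurfaces in dimension $n\geq3$. Brunella \cite{Bru} confirmed this in compact K\"ahler manifolds when the Levi foliation extends holomorphically. Ohsawa \cite{O1} and Biard and Iordan \cite{BI} went on to treat smooth hypersurfaces in such manifolds. Ohsawa \cite[Conjecture 5.1]{O2} conjectured that no assumption on the ambient manifold is needed, and this is asserted in \cite[Theorem 1.1]{Bri}. We shall see that the conjecture, and hence that theorem as stated, is false for every $n\geq 3$. The results in the K\"ahler setting are not affected.

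The positivity in question can be measured. Let $\delta$ be a smooth defining function of a closed real hypersurface $M$ in a hermitian manifold $(X,\omega_X)$. Its \emph{Diederich--Fornaess exponent} $\eta(\delta)$ is the supremum of the $\eta\in(0,1)$ for which there is $c>0$ with
\begin{equation}\label{DF}
i\pa\opa(-\delta^\eta)\geq c\,\delta^\eta\omega_X\quad\text{on }\{\delta>0\}\text{ near }M.
\end{equation}
It is $0$ if there is no such $\eta$. The supremum over all $\delta$ is the \emph{Diederich--Fornaess index}. For Levi-flat $M$, the index is positive exactly when the normal bundle is positive along the leaves. Adachi and Brinkschulte, and independently Fu and Shaw, found a universal bound:

\begin{Theorem*}[\cite{AB1}, \cite{FS}; see also \cite{A2}]
A relatively compact domain with smooth Levi-flat boundary in a complex manifold of dimension $n$ has Diederich--Fornaess index at most $1/n$.
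\end{Theorem*}

For $n=2$ the bound is attained by a disc bundle over a compact Riemann surface \cite{A3}. For $n\geq3$ we know of no earlier example with positive index, and \cite{Bri} would exclude one (cf.\ \cite{AY}). Our purpose is to show that the bound is sharp in every dimension and to find all the extremal hypersurfaces.

Let $\HH$ be the upper half-plane, and let $S_n$ be the group of transformations
\[
z_j\longmapsto a_jz_j+b_j\quad(1\leq j\leq n),\qquad a_j>0,\quad b_j\in\R,\quad a_1\cdots a_n=1
\]
of $\HH^{n-1}\times\C$. For a cocompact lattice $\Gamma\subset S_n$ put
\[
M_\Gamma=\Gamma\backslash(\HH^{n-1}\times\R)\ \subset\ X_\Gamma=\Gamma\backslash(\HH^{n-1}\times\C).
\]
Every totally real number field of degree $n$ provides such a lattice, and then $M_\Gamma$ bounds a Hilbert modular cusp.

\begin{MainTheorem}
Let $n\geq3$.
\begin{enumerate}
\item There is a compact complex manifold of dimension $n$ containing a closed real-analytic Levi-flat real hypersurface with positive normal bundle, which bounds a domain of Diederich--Fornaess index $1/n$.
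\item A connected closed $\mathcal C^\infty$-smooth Levi-flat real hypersurface in a complex manifold of dimension $n$ has a defining function $\delta$ with $\eta(\delta)=1/n$ if and only if it is CR diffeomorphic to $M_\Gamma$ for some cocompact lattice $\Gamma\subset S_n$.
\end{enumerate}
\end{MainTheorem}

Part (2) fails for $n=2$, as the disc bundle shows. Without extremality we obtain the following substitute for Ohsawa's conjecture, which needs no ambient manifold.

\begin{Theorem}\label{affine}
Let $M$ be a closed, connected, transversely oriented, $\mathcal C^\infty$-smooth Levi-flat CR manifold of dimension at least $5$ with positive normal bundle. Then its Levi foliation has a smooth transverse affine structure, and the holonomy representation $\pi_1(M)\to\Aff$ has non-abelian image.
\end{Theorem}

We do not classify the non-extremal hypersurfaces. In particular, we leave open whether an index equal to $1/n$ is always attained by a defining function.

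\medskip

Our starting point is taken from \cite{AB2}. There the infinitesimal holonomy is encoded in a leafwise $(1,0)$-form $\alpha$, and an integral formula shows that $\alpha$ cannot be everywhere small compared with the ambient curvature. We compare $\alpha$ with the curvature of the normal bundle and ask what happens when the resulting bound is attained. The integral formula then makes $|\alpha|$ constant, so the vector field dual to $\alpha$ generates a volume-preserving flow. This flow contracts the transverse direction at rate $n-1$, while a Schwarz lemma bounds its distortion along the leaves by the rate $1$. For $n\geq3$ the gap between these rates splits the universal cover as a product. A volume count then exhibits the leaves as tube domains, and Dirichlet's unit theorem identifies them.

The manifolds $X_\Gamma$ themselves are classical. They appear in the constructions of Sankaran \cite{Sa} and Oeljeklaus and Toma \cite{OT}, and $M_\Gamma$ carries the Liouville pairs of Massot, Niederkr\"uger and Wendl \cite{MNW}. What seems to have gone unnoticed is their bearing on the questions above.

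\medskip

In \S\ref{sect:prelim} we fix notation, express $\eta(\delta)$ through $\alpha$, and examine $M_\Gamma$. The integral formula is in \S\ref{sect:integral}, and Theorem \ref{affine} is proved in \S\ref{sect:affine}. We establish the Schwarz-type inequality in \S\ref{sect:schwarz} and the splitting in \S\ref{sect:splitting}, and complete the classification in \S\ref{sect:proof}. Appendix \ref{sect:sections} compares our examples with the argument of \cite{Bri}.

\section{Preliminaries on the normal bundle}\label{sect:prelim}

\subsection{The form $\alpha$}
Throughout, $m=n-1$, and $M$ is a closed, connected, transversely oriented smooth Levi-flat CR manifold of dimension $2m+1$. It has charts $(z,t)\in\C^m\times\R$ whose transition maps are holomorphic in $z$ and send $t$ to an increasing function of $t$. The plaques $\{t=\mathrm{const}\}$ define the Levi foliation $\F$. We write $J$ for the complex structure of the leaves and $d_\F=\pa+\opa$ for the leafwise differential.

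Let $\theta$ be a positive smooth $1$-form with kernel $T\F$. In a chart, $\theta=h\,dt$ with $h>0$, and $h^2$ is a hermitian metric on the normal bundle. Put $\varphi=-\log h$. A change of chart adds a function of $t$ to $\varphi$, so the leafwise forms
\[
\alpha=\pa\log h,\qquad \beta=d_\F\varphi,\qquad \lambda=-\tfrac12\,\beta\circ J,\qquad \omega=d_\F\lambda=i\pa\opa\varphi
\]
are globally defined. The form $\alpha$ is the one in \cite{AB2}, and $2\omega$ is the curvature of $h^2$. The normal bundle is \emph{positive} if $\omega>0$ for some $\theta$. In that case $g=\omega(\cdot,J\cdot)$ is a K\"ahler metric on the leaves, and we set $|\alpha|^2=\varphi^{j\bar k}\varphi_j\varphi_{\bar k}$, where $(\varphi^{j\bar k})$ is inverse to $(\varphi_{j\bar k})$.

\subsection{The Diederich--Fornaess exponent}
If $M$ is a real hypersurface with defining function $\delta$, we take $\theta=(d\delta\circ J)|_{TM}$. Multiplying $\delta$ by positive functions yields all positive $\theta$. The next lemma is due to Adachi \cite{A1} and Adachi and Yum \cite{AY}. We include its short proof.

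\begin{Lemma}\label{exponent}
We have $\eta(\delta)>0$ if and only if $\omega>0$, and then
\[
\eta(\delta)=\bigl(1+\max_M|\alpha|^2\bigr)^{-1}.
\]
\end{Lemma}

\begin{proof}
In this proof $\pa$ and $\opa$ are the ambient operators. Extend the local CR function $t$ to a smooth function $w$ such that $\opa w$ vanishes to infinite order on $M$, and put $y=\im w$. Then $\delta=\tilde hy$ with $\tilde h|_M=h$, and $\pa\opa y$ vanishes to infinite order on $M$. Choose a $(1,0)$-field $\nu$ with $\pa y(\nu)=1$. We evaluate
\[
\eta^{-1}\delta^{-\eta}\,\pa\opa(-\delta^\eta)=\pa\opa(-\log\delta)-\eta\,\pa\log\delta\wedge\opa\log\delta
\]
on $\xi+by\nu$, where $\xi\in\Ker\pa y$ and $b\in\C$. As $y\to0$, this hermitian form in $(\xi,b)$ converges locally uniformly to
\[
\varphi_{j\bar k}\xi^j\ol{\xi^k}+|b|^2-\eta\,|\alpha(\xi)+b|^2.
\]
The minimum over $b$ is $\varphi_{j\bar k}\xi^j\ol{\xi^k}-\frac{\eta}{1-\eta}|\alpha(\xi)|^2$. Hence \eqref{DF} holds for some $c>0$ if and only if $\omega>\frac{\eta}{1-\eta}\,i\alpha\wedge\ol\alpha$ on $M$. This means that $\omega>0$ and $|\alpha|^2<(1-\eta)/\eta$.
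\end{proof}

\subsection{Hilbert modular cusps}\label{subsect:cusp}
Write $z_j=x_j+iy_j$. The function $\delta=y_1\cdots y_n$ on $\HH^{m}\times\C$ is $S_n$-invariant, and $S_n$ acts simply transitively on each of its level sets. For a cocompact lattice $\Gamma$, the quotient $X_\Gamma$ is therefore a complex manifold diffeomorphic to $M_\Gamma\times\R$. In it, $M_\Gamma=\{\delta=0\}$ is a closed real-analytic Levi-flat hypersurface. With $t=x_n$ we find
\begin{equation}\label{model}
h=y_1\cdots y_m,\qquad \alpha=\sum_{j=1}^m\frac{dz_j}{2iy_j},\qquad
\omega=\sum_{j=1}^m\frac{i\,dz_j\wedge d\ol z_j}{4y_j^2},\qquad|\alpha|^2=m.
\end{equation}
Thus the normal bundle is positive, and $\eta(\delta)=1/n$ by Lemma \ref{exponent}.

Let $K$ be a totally real field of degree $n$, with embeddings $\sigma_1,\dots,\sigma_n$, ring of integers $\mathcal O_K$ and group of totally positive units $U_K$. The maps
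\[
z_j\longmapsto\sigma_j(u)z_j+\sigma_j(a),\qquad u\in U_K,\quad a\in\mathcal O_K,
\]
form a subgroup $\Gamma_K\subset S_n$. It is a cocompact lattice, because $\mathcal O_K$ is a lattice in $\R^n$ and, by Dirichlet's theorem, $u\mapsto(\log\sigma_j(u))_{j\leq m}$ embeds $U_K$ as a lattice in $\R^m$.

\begin{Proposition}\label{compact}
$X_{\Gamma_K}$ is an open subset of a compact complex manifold, which $M_{\Gamma_K}$ divides into two domains.
\end{Proposition}

\begin{proof}
The side $\{\delta>0\}=\Gamma_K\backslash\HH^n$ is a Hilbert modular cusp. Adding one point at $\delta=+\infty$ turns it into a normal complex space \cite[Chapter II]{vdG}. Choose $\kappa\in K$ with $\sigma_n(\kappa)<0$ and $\sigma_j(\kappa)>0$ for $j<n$. The map $z_j\mapsto\sigma_j(\kappa)z_j$ identifies $\{\delta<0\}$ with the cusp of type $(\kappa\mathcal O_K,U_K)$, so we can add a point at $\delta=-\infty$ as well. The resulting space is compact, and we resolve its two singular points.
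\end{proof}

\section{An integral formula}\label{sect:integral}

Assume $\omega>0$. Then $dv=\theta\wedge\omega^m$ is a volume form on $M$. Let $Z$ be the leafwise vector field defined by $\iota_Z\omega=\lambda$. Explicitly, $Z=\operatorname{Re}(\varphi^{j\bar k}\varphi_{\bar k}\,\pa/\pa z_j)$, so $\beta(Z)=|\alpha|^2$. Its flow $f_s$ preserves each leaf and therefore acts on leafwise tensors.

The following identity plays the role that Griffiths' formula has in \cite{AB2}. It is essentially the one behind \cite{A2}.

\begin{Theorem}\label{integral}
We have $\Lie_Z\,dv=(m-|\alpha|^2)\,dv$. Consequently
\[
\int_M|\alpha|^2\,dv=m\int_Mdv.
\]
\end{Theorem}

\begin{proof}
Along the leaves, $\Lie_Z\omega=d_\F\lambda=\omega$. Moreover $\Lie_Z\theta=(Z\log h)\,\theta=-|\alpha|^2\theta$. This gives the first identity, and Stokes' theorem gives the second.
\end{proof}

We call $\theta$ \emph{extremal} if $\omega>0$ and $|\alpha|^2\equiv m$. Lemma \ref{exponent} and Theorem \ref{integral} yield:

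\begin{Corollary}\label{equality}
Every defining function of $M$ satisfies $\eta(\delta)\leq1/n$, with equality if and only if its form $\theta$ is extremal. In that case $f_s$ preserves $dv$.
\end{Corollary}

\section{Transverse affine structures}\label{sect:affine}

This section proves Theorem \ref{affine} and is not used afterwards. Assume $m\geq2$ and $\omega>0$. We first construct an affine structure of low regularity by an $L^2$-estimate. We then show that it is smooth, by an argument in the manner of Ghys and Tsuboi \cite{GT}.

\begin{Lemma}\label{L2}
On the transversal of each chart there is a $\mathcal C^1$ coordinate $u=u(t)$, with $du/dt>0$, such that the transition maps between these coordinates are locally affine.
\end{Lemma}

\begin{proof}
Choose a smooth $1$-form $\mu$ on $M$ with $d\theta=\mu\wedge\theta$. In a chart, $\mu=d\log h-q\,dt$ for a smooth function $q$. Under a change of chart,
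\begin{equation}\label{law}
q\,dt=q'\,dt'+d\log(dt'/dt).
\end{equation}
Hence $d_\F q\otimes dt$ is a global leafwise $1$-form with values in the conormal bundle.

For a leafwise form $\psi\otimes dt$ with values in this bundle, put $\|\psi\|^2=\int_M|\psi|^2h^{-2}dv$. Locally the integrand is $|\psi|^2e^{\varphi}\,dt\wedge\omega^m$. Formal adjoints on $M$ are therefore the leafwise adjoints for the weight $e^\varphi$, whose curvature is $-\omega$. Let $D'$ be the $(1,0)$-part of the corresponding Chern connection. For smooth $\psi$ of total degree $k$, the Bochner--Kodaira--Nakano identity \cite[Chapter VII]{Dem} gives
\begin{equation}\label{BKN}
\|\opa\psi\|^2+\|\opa^*\psi\|^2=\|D'\psi\|^2+\|D'^*\psi\|^2+(m-k)\|\psi\|^2.
\end{equation}
By Friedrichs' lemma on the compact manifold $M$, this extends to all $\psi$ with $\psi$, $\opa\psi$ and $\opa^*\psi$ in $L^2$.

Since $m\geq2$, the estimate in bidegree $(0,1)$ gives, by the usual Hilbert space argument, an $L^2$ section $v\,dt$ with $\opa v=\opa q$. The case $k=0$ shows that $\pa v\in L^2$. Then $\pa q-\pa v$ is a $\opa$-closed $L^2$ form of bidegree $(1,0)$, so it vanishes by \eqref{BKN}. Replacing $v$ by its real part, we obtain real functions $p=q-v$ that depend only on $t$, are locally square integrable, and obey \eqref{law}. Define $u$ by $du/dt=\exp\int p\,dt$. Then \eqref{law} says that $du/du'$ is locally constant.
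\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Let $\Sigma\subset M$ be the set of points near which $u$ is not smooth. It is closed and saturated. Suppose it is non-empty.

Since $\varphi$ has no local maximum on a leaf, compactness gives $c>0$ such that every point starts a leafwise path of bounded length along which $\int\beta\geq c$. Concatenating such paths produces points $p_0,p_1,\ldots$ on one leaf of $\Sigma$. Measured by $\theta$, the holonomy from $p_i$ to $p_j$ has derivative at most $e^{-c(j-i)}$ at $p_i$.

This holonomy is affine in the coordinates $u$, and $du$ is comparable with $\theta$ on a finite atlas. By induction on $j$, the holonomy is defined on a transverse interval about $p_i$ of length independent of $i$ and $j$, and it contracts this interval by a factor $O(e^{-c(j-i)})$. Choose $p_i$ and $p_j$ close together with $j-i$ large. We get a smooth holonomy map of an interval into itself with a hyperbolic attracting fixed point. The fixed point lies in $\Sigma$, being the limit of the iterates of $p_i$.

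By Sternberg's theorem \cite{St}, this map is linear in some smooth coordinate $u_1$ centred at the fixed point. It is also linear in $u$, once $u$ is centred there. The $\mathcal C^1$ map $u\circ u_1^{-1}$ commutes with a linear contraction, so it is linear. Thus $u$ is smooth at the fixed point, a contradiction.

On the universal cover we now have a developing map $u$, and $\theta=e^{-\varphi}du$ with $\varphi$ globally defined. If a deck transformation sends $u$ to $au+b$, it sends $\varphi$ to $\varphi+\log a$. An abelian subgroup of $\Aff$ either consists of translations or fixes a point $u_0$. In the first case $\varphi$ descends to $M$. In the second case $\{u=u_0\}$ projects to a union of compact leaves, and is empty because $\omega=d_\F\lambda$ is an exact K\"ahler form. Then $\varphi-\log|u-u_0|$ descends to $M$. Either way we obtain a function on $M$ that is strictly plurisubharmonic on the leaves, which the maximum principle forbids.
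\end{proof}

\section{A Schwarz-type inequality}\label{sect:schwarz}

From now until the end of the classification, $m\geq2$ and $\theta$ is extremal. Put $Y=JZ$. We have
\[
\iota_Z\omega=\lambda,\quad\iota_Y\omega=-\tfrac12\beta,\quad
\beta(Z)=m,\quad\lambda(Y)=\tfrac m2,\quad\beta(Y)=\lambda(Z)=0.
\]
Cartan's formula gives
\begin{equation}\label{lie}
\begin{aligned}
\Lie_Z\beta&=0,&\Lie_Z\lambda&=\lambda,&\Lie_Z\omega&=\omega,&\Lie_Z\theta&=-m\theta,\\
\Lie_Y\beta&=0,&\Lie_Y\lambda&=-\tfrac12\beta,&\Lie_Y\omega&=0,&\Lie_Y\theta&=0.
\end{aligned}
\end{equation}
Applying $\Lie_Z$ to $\iota_Y\omega=-\beta/2$ yields $[Z,Y]=-Y$.

Identify $\zeta=x+iy\in\HH$ with the map $r\mapsto yr+x$ in $\Aff$. The left-invariant fields $-y\pa_y$ and $y\pa_x=J(-y\pa_y)$ satisfy the same relation as $Z$ and $Y$. So $Z$ and $Y$ generate a right action $R_\zeta$ of $\HH$ on $M$, with $R_i=\mathrm{id}$ and $R_{ie^{-s}}=f_s$. Locally free actions of this group on $3$-manifolds were studied by Ghys \cite{Gh}.

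The leafwise form $\omega_0=\omega-\frac1m\beta\wedge\lambda$ has kernel $\langle Z,Y\rangle$, and \eqref{lie} implies
\begin{equation}\label{scale}
R_\zeta^*\omega_0=(\im\zeta)^{-1}\omega_0,\qquad R_\zeta^*\theta=(\im\zeta)^m\theta.
\end{equation}
For $p\in M$, let $\mathcal S_p$ be the Siegel space of complex structures on $Q_p=T_p\F/\langle Z,Y\rangle$ that are compatible with $\omega_0$. By \eqref{scale}, $R_\zeta^*J$ induces a point $J_p(\zeta)\in\mathcal S_p$.

\begin{Lemma}\label{period}
The map $J_p:\HH\to\mathcal S_p$ is holomorphic, where a complex structure is represented by its $(0,1)$-subspace.
\end{Lemma}

\begin{proof}
Let $W$ be a local section of $T^{0,1}\F$. The derivative of $(R_\zeta^*W)_p$ along the $(0,1)$-field $-y\pa_y+iy\pa_x$ of $\HH$ is $(R_\zeta^*[Z+iY,W])_p$. Since $Z+iY$ is of type $(0,1)$ and the leaves are complex manifolds, the bracket again lies in $T^{0,1}\F$.
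\end{proof}

The next estimate parallels Forni's bound for the Hodge norm along Teichm\"uller geodesics \cite{Fo}.

\begin{Proposition}\label{schwarz}
For $v\in T\F$ and $s\geq0$ we have $|v|\leq|df_s(v)|\leq e^s|v|$.
\end{Proposition}

\begin{proof}
Put $E=\Ker\beta\cap\Ker\lambda$. The splitting $T\F=\R Z\oplus\R Y\oplus E$ is orthogonal and $f_s$-invariant. The fields $Z$ and $Y$ have constant length, and $df_s(Z)=Z$, $df_s(Y)=e^sY$. It remains to treat $0\neq v\in E_p\simeq Q_p$.

Choose a symplectic basis of $Q_p$ beginning with $v$. It identifies $\mathcal S_p$ with the symmetric matrices $\tau$ having $\im\tau>0$, in such a way that
\[
N(\zeta):=\omega_0(v,J_p(\zeta)v)=\bigl((\im\tau(\zeta))^{-1}\bigr)_{11}.
\]
By Lemma \ref{period}, $\im\tau(\zeta)$ is harmonic in $\zeta$. Harnack's inequality gives
\[
e^{-s}\im\tau(i)\leq\im\tau(ie^{-s})\leq e^s\im\tau(i)
\]
as quadratic forms, and the same bounds follow for the inverse matrices. Hence $e^{-s}|v|^2\leq N(ie^{-s})\leq e^s|v|^2$. Finally, $|df_s(v)|^2=e^sN(ie^{-s})$ by \eqref{scale}.
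\end{proof}

\section{Splitting of the universal cover}\label{sect:splitting}

We now construct a foliation by curves, transverse to $\F$, whose holonomy preserves the whole geometry of the leaves. The assumption $m\geq2$ is essential here. Below, $\nabla$ is the leafwise Levi-Civita connection.

\begin{Lemma}\label{stable}
There is a continuous vector field $T$ on $M$ with $\theta(T)=1$ and $df_s(T)=e^{-ms}T$. Its first derivatives along the leaves exist and are continuous on $M$.
\end{Lemma}

\begin{proof}
Take a smooth field $T_0$ with $\theta(T_0)=1$. By \eqref{lie}, $W=[Z,T_0]-mT_0$ is tangent to $\F$. Proposition \ref{schwarz} gives $|f_s^*W|\leq C$ for $s\geq0$. Therefore
\[
T:=\lim_{s\to\infty}e^{-ms}f_s^*T_0=T_0+\int_0^\infty e^{-ms}f_s^*W\,ds
\]
exists and has the first two properties.

The Lie derivative $B=\Lie_Z\nabla$ is a smooth leafwise tensor, and $f_s^*\nabla=\nabla+\int_0^sf_r^*B\,dr$. Thus for $v\in T\F$,
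\[
\nabla_v(f_s^*W)=\bigl(f_s^*(\nabla W)\bigr)(v)-\int_0^s(df_r)^{-1}B\bigl(df_r(v),f_{s-r}^*W\bigr)\,dr.
\]
By Proposition \ref{schwarz}, the right-hand side has norm at most $Ce^s|v|$. Since $m>1$, we may differentiate the integral defining $T$ along the leaves.
\end{proof}

In a chart, $hT=\pa_t+V(z,t)$, where $V$ and its first $z$-derivatives are continuous. So $T$ is uniquely integrable, and sliding along its orbits defines $\mathcal C^1$ diffeomorphisms between nearby plaques. We call them \emph{$T$-holonomies}. Let $H$ be the $T$-holonomy along a segment starting at $p$, of small $\theta$-length $\ell$. In a fixed finite atlas, $H(p)=p+O(\ell)$ and $dH_p=I+O(\ell)$. For each smooth leafwise tensor $S$ it follows that
\begin{equation}\label{short}
|H^*S-S|(p)\leq C_S\,\ell.
\end{equation}

\begin{Proposition}\label{holonomy}
Every $T$-holonomy preserves $\beta$, $\lambda$, $\omega$ and $J$. The field $T$ is smooth.
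\end{Proposition}

\begin{proof}
Let $H$ and $p$ be as above. Then $H_s=f_s\circ H\circ f_s^{-1}$ is the $T$-holonomy along a segment of length $e^{-ms}\ell$ starting at $f_s(p)$. If $S$ is a leafwise $k$-form with $f_s^*S=e^{as}S$, then
\[
H^*S-S=e^{-as}f_s^*(H_s^*S-S).
\]
By \eqref{short} and Proposition \ref{schwarz}, the norm of this at $p$ is $O(e^{(k-a-m)s})$. For $S=\beta,\lambda,\omega$ the difference $k-a$ equals $1,0,1$ respectively, which is less than $m$. Letting $s\to\infty$, we see that $H$ preserves these three forms. It therefore preserves $Z$, $Y$, $E$ and $\omega_0$.

Consequently the flows of $Z$ and $Y$ commute with the $T$-holonomies, so every $R_\zeta$ maps $T$-orbits to $T$-orbits. By \eqref{scale}, $H_\zeta=R_\zeta\circ H\circ R_\zeta^{-1}$ is the $T$-holonomy along a segment of length $(\im\zeta)^m\ell$. Compare the two holomorphic maps
\[
J_p,\quad H^*J_{H(p)}\ :\ \HH\longrightarrow\mathcal S_p.
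\]
At $\zeta$, their distance in the invariant metric equals the distance between $J$ and $H_\zeta^*J$ in $\mathcal S_{R_\zeta(p)}$. By \eqref{short} this is $O((\im\zeta)^m)$ as $\im\zeta\to0$, uniformly in $\operatorname{Re}\zeta$. In the bounded realization of $\mathcal S_p$, the difference of the two maps is thus a bounded holomorphic function with zero boundary values on $\R$. It vanishes identically. Taking $\zeta=i$ gives $H^*J=J$ on $E_p$. This also holds on $\langle Z,Y\rangle$, so $H$ is holomorphic.

The diffeomorphism $f_1$ contracts $\R T$ uniformly and contracts no vector of the invariant complement $T\F$. By the strong stable manifold theorem \cite{HPS}, the line field $\R T$ is tangent to a family of $\mathcal C^\infty$ curves that is continuous in every $\mathcal C^r$ topology. By unique integrability these curves are the $T$-orbits. In a chart, write them as $t\mapsto(P(z,t),t)$ with $P(z,0)=z$. Then $P$ is holomorphic in $z$, and each of its $t$-derivatives is locally bounded. By Cauchy's formula $P$ is smooth, and hence so is $T$.
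\end{proof}

\begin{Corollary}\label{product}
The universal cover of $M$ is CR diffeomorphic to $L\times\R$, where $L$ is a connected complete K\"ahler manifold. There is a function $\varphi$ on $L$ with $\omega=i\pa\opa\varphi$ and $\theta=e^{-\varphi}dt$. Deck transformations have the form
\begin{equation}\label{deck}
\gamma(p,t)=(\gamma p,\ \chi(\gamma)t+b(\gamma)),\qquad\varphi(\gamma p)=\varphi(p)+\log\chi(\gamma),
\end{equation}
where $p\mapsto\gamma p$ is a holomorphic isometry of $L$.
\end{Corollary}

\begin{proof}
Extend $\beta$ to a $1$-form on $M$ by $\beta(T)=0$. It is closed by Proposition \ref{holonomy}, and $d\theta=-\beta\wedge\theta$. On the universal cover we can therefore write $\beta=d\varphi$ and $e^\varphi\theta=dt$. The field $e^{-\varphi}T$ is complete, because $T$ is complete and $T\varphi=0$. Its flow translates $t$ and preserves $J$ and $\varphi$. This identifies the cover with $L\times\R$, where $L=\{t=0\}$. The metric of $L$ is complete since $M$ is compact. Deck transformations preserve both foliations and the forms $\beta$ and $\theta$, which gives \eqref{deck}.
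\end{proof}

\section{Proof of the main theorem}\label{sect:proof}

Divide $L\times\R$ by the deck transformations that act trivially on $\R$, and keep the same notation for the quotient. We then have $M=\Gamma\backslash(L\times\R)$, with $\Gamma$ acting as in \eqref{deck} and embedded in $\Aff$ by its action on $t$. We record three facts.
\begin{enumerate}
\item[(a)] The character $\chi$ is non-trivial. Otherwise $\varphi$ would descend to $M$ and attain a maximum.
\item[(b)] $\Gamma$ fixes no $t_0\in\R$. Otherwise the unbounded function $(t-t_0)e^{-\varphi}$ would descend to $M$.
\item[(c)] $\Gamma$ acts faithfully on $L$. Indeed, the kernel is a discrete group of translations of $\R$ that is stable under multiplication by $\chi(\Gamma)$, so it is trivial by (a).
\end{enumerate}

Let $G$ be the closure of $\Gamma$ in the isometry group of $L$. It is a Lie group acting properly and holomorphically, and $\chi$ extends to $G$ by \eqref{deck}. Let $A$ be the identity component of $G$, and let $\Gamma_0$ consist of the elements of $\Gamma$ whose action on $L$ lies in $A$. The next lemma is a case of Carri\`ere's description of Riemannian flows \cite{C}.

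\begin{Lemma}\label{abelian}
The group $A$ is abelian and preserves $\varphi$, and $\Gamma_0$ is a cocompact lattice in $A\times\R$.
\end{Lemma}

\begin{proof}
The maps $(p,t)\mapsto(\gamma p,\chi(\gamma)t+b)$, with $\gamma\in G$ and $b\in\R$, form a Lie group $\widehat G$ acting properly on $L\times\R$. It contains $\Gamma$ as a cocompact lattice.

By the Zassenhaus lemma \cite[Theorem 8.16]{R}, $\widehat G$ has a neighborhood of the identity such that every discrete subgroup generated by elements of this neighborhood is nilpotent. The maps $(\gamma,b)\mapsto(\gamma,\varepsilon b)$ are automorphisms of $\widehat G$. Taking $\varepsilon$ small, we see that any two elements of $\Gamma$ whose images in $G$ lie in a fixed small neighborhood of the identity generate a nilpotent group. They commute, because nilpotent subgroups of $\Aff$ are abelian. Hence $A$ is abelian, and by (c) so is $\Gamma_0$.

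If $\Gamma_0$ contained an element with $\chi\neq1$, it would have a unique fixed point in $\R$. As $\Gamma_0$ is normal, $\Gamma$ would fix this point, contrary to (b). So $\chi=1$ on $\Gamma_0$, and by density on $A$. Finally, $\Gamma_0$ is the intersection of a cocompact lattice with the open subgroup $A\times\R$, and is therefore cocompact in that subgroup.
\end{proof}

\begin{Lemma}\label{dimension}
The group $A$ is isomorphic to $\R^m$ and acts freely on $L$ with Lagrangian orbits.
\end{Lemma}

\begin{proof}
Let $A_c$ be the maximal compact torus of $A$. Choose a basis $\xi_1,\dots,\xi_k$ of the Lie algebra of $A$ whose first $j$ members span that of $A_c$, and view them as vector fields on $L$. They commute and preserve $\lambda$, so $\omega(\xi_a,\xi_b)=0$.

All stabilizers lie in $A_c$. A torus has countably many closed subgroups, and the fixed set of a non-trivial isometry is nowhere dense. So some point has trivial stabilizer. Its orbit is isotropic, which gives $k\leq m$.

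Conjugation by $\gamma\in\Gamma$ preserves the lattice $\Gamma_0\subset A\times\R$, so $|\det\Ad\,\gamma|\,\chi(\gamma)=1$, where $\Ad$ acts on the Lie algebra of $A$. It also preserves $A_c$, on which its determinant is $\pm1$. Hence the functions
\[
v=e^{-\varphi}\,|\xi_1\wedge\dots\wedge\xi_k|,\qquad v_c=|\xi_1\wedge\dots\wedge\xi_j|
\]
descend to $M$. Here an empty product has norm $1$.

The group $A$ preserves $Z$, so $df_s(\xi_a)=\xi_a$. By Proposition \ref{schwarz}, $df_s$ has norm at most $e^s$ on the quotient $\langle\xi_1,\dots,\xi_k\rangle/\langle\xi_1,\dots,\xi_j\rangle$. Also $\varphi\circ f_s=\varphi+ms$. Wherever $v(p)>0$, we therefore have
\[
\frac{v(f_sp)}{v(p)}\leq e^{(k-j-m)s}\,\frac{v_c(f_sp)}{v_c(p)}\qquad(s\geq0).
\]
The flow preserves volume by Corollary \ref{equality}, so the non-empty open set $\{v>0\}\subset M$ contains a recurrent point. Along its return times both ratios tend to $1$. Thus $k-j\geq m$, which forces $k=m$ and $j=0$.
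\end{proof}

We use the following theorem of Shima \cite{Sh} (see also \cite{SY}).

\medskip
{\it Let $B$ be a connected flat affine manifold with a Riemannian metric that is locally the Hessian of a function. If a group of affine isometries acts cocompactly on $B$, then the developing map identifies the universal cover of $B$ with a convex domain.}
\medskip

\begin{Lemma}\label{tube}
$L$ is biholomorphic to a tube $\R^m+iD$ over a convex domain $D\subset\R^m$, on which $A$ acts by real translations. Each $\gamma\in\Gamma$ acts by a complex affine map with real linear part $\Ad\,\gamma$, and $\Gamma_0=\Ker\chi$.
\end{Lemma}

\begin{proof}
By Lemma \ref{dimension}, the $(1,0)$-parts of $\xi_1,\dots,\xi_m$ form a commuting holomorphic frame. So there are local holomorphic coordinates $z=x+iy$, unique up to translation, with $\xi_a=\pa/\pa x_a$. Elements of $\Gamma$ are affine in these coordinates, with linear part $\Ad\,\gamma$.

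The coordinates $y$ define an affine structure on $B=L/A$. The function $\varphi$ descends to $B$ and has positive definite Hessian. The group $\Gamma$ preserves this Hessian and acts cocompactly on $B$. By Shima's theorem, the universal cover of $L$ is a tube $\R^m+iD$ with $D$ convex.

A translation of this tube that preserves $\varphi$ is real, since a strictly convex function cannot be periodic on a line. Deck transformations over $L$ are such translations. Because $A$ acts freely on $L$, they are trivial, and $L=\R^m+iD$.

An element of $\Ker\chi$ is a translation in $\Aff$, so it commutes with $\Gamma_0$ and hence with $A$. It therefore acts on $L$ as a translation preserving $\varphi$, and belongs to $\Gamma_0$.
\end{proof}

\medskip
{\bf Proof of the Main Theorem.}
Part (1) follows from \eqref{model}, Proposition \ref{compact} and Corollary \ref{equality}.

For (2), suppose first that $M$ is CR diffeomorphic to some $M_\Gamma$. Then $M$ is transversely orientable and carries an extremal $\theta$ by \eqref{model}. This form comes from a defining function, whose exponent is $1/n$.

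Conversely, suppose $\eta(\delta)=1/n$. By Corollary \ref{equality}, $\theta$ is extremal, so the preceding lemmas apply. Put $U=\chi(\Gamma)\subset\R_{>0}$. It is a finitely generated torsion-free abelian group, and $U\simeq\Gamma/\Gamma_0\simeq G/A$ acts properly and cocompactly on the convex domain $D$. Hence $U\simeq\Z^m$.

The homomorphism $b$ embeds $\Gamma_0\simeq\Z^{n}$ in $\R$, and conjugation by $\gamma$ acts on $b(\Gamma_0)$ as multiplication by $\chi(\gamma)$. So $U$ consists of units of the number field $K=\Q(U)$, and $\Gamma_0\otimes\Q$ is a vector space over $K$. In particular $[K:\Q]\leq n$. Since $U$ has rank $n-1$, Dirichlet's theorem shows that $K$ is totally real of degree $n$ and that $U$ has finite index in its unit group.

Let $\sigma_1,\dots,\sigma_n$ be the embeddings of $K$, with $\sigma_n$ the given one. The action of $U$ on $\Gamma_0\otimes\R=A\times\R$ is diagonalizable with characters $\sigma_1,\dots,\sigma_n$, and $\sigma_n$ belongs to the factor $\R$. After a real linear change of $z$, an element $\gamma$ with $\chi(\gamma)=u$ acts by
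\[
z_j\longmapsto\sigma_j(u)z_j+b_j(\gamma)\quad(j\leq m),\qquad t\longmapsto\sigma_n(u)t+b(\gamma).
\]
The induced affine action of the abelian group $U$ on each $y_j$ has non-trivial linear part, and so has a fixed point. Moving these points to $0$ makes all the $b_j(\gamma)$ real.

Now $D\cap\{y_j=0\}$ is empty. Otherwise $\Z^m$ would act freely and properly on a convex set of dimension $m-1$, which its cohomological dimension forbids. After changing the signs of some $z_j$, we have $D\subset\R_{>0}^m$, and all $\sigma_j(u)$ are positive. The set $D/U$ is open and compact in the torus $\R^m_{>0}/U$, so $D=\R_{>0}^m$. Thus $L=\HH^m$.

Since $\sigma_1(u)\cdots\sigma_n(u)=1$, the group $\Gamma$ lies in $S_n$. It acts properly and cocompactly on $\HH^m\times\R$, so it is a cocompact lattice, and $M=M_\Gamma$. \hfill$\square$

\appendix
\section{CR sections that do not extend}\label{sect:sections}

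The argument of \cite{Bri} reduces Ohsawa's conjecture to the K\"ahler case. Its key step is that $\mathcal C^4$ CR sections of high powers of the normal bundle extend holomorphically to a neighborhood of $M$ (Proposition 7.2 in the arXiv version). On $X_{\Gamma_K}$, the normal bundle of $M_{\Gamma_K}$ extends as the flat bundle generated by $\pa/\pa z_n$. For this extension the step fails, as the following explicit sections show.

\begin{Proposition}
For every $\ell\geq1$, the $\ell$-th power of the normal bundle of $M_{\Gamma_K}$ has a CR section that is of class $\mathcal C^{\ell-1}$ but not of class $\mathcal C^\ell$.
\end{Proposition}

\begin{proof}
On $\HH^m\times\R$ consider
\[
F(z,t)=\sum_{u\in U_K}\sigma_n(u)^{-\ell}\exp2\pi i\Bigl(\sigma_n(u)t+\sum_{j\leq m}\sigma_j(u)z_j\Bigr).
\]
Differentiate a term $k$ times in $t$ and $a_j$ times in $z_j$. On a compact set the result is bounded by
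\[
C\prod_{j\leq m}\sigma_j(u)^{\ell-k+a_j}e^{-c\,\sigma_j(u)}
\]
with $c>0$, because $\sigma_n(u)^{-1}=\sigma_1(u)\cdots\sigma_m(u)$. The vectors $(\log\sigma_j(u))_{j\leq m}$ form a lattice, so these bounds are summable when $k<\ell$. Hence $F$ is of class $\mathcal C^{\ell-1}$ and holomorphic in $z$.

Traces of algebraic integers are integers, so $F$ is invariant under $\mathcal O_K$. A unit $u$ multiplies it by $\sigma_n(u)^\ell$. Thus $F\,(\pa/\pa z_n)^{\otimes\ell}$ is a CR section over $M_{\Gamma_K}$.

On the torus $\{y_1=\dots=y_m=1\}/\mathcal O_K$, the Fourier coefficient of $\pa_t^\ell F$ indexed by $u$ has modulus $(2\pi)^\ell\exp(-2\pi\sum_{j\leq m}\sigma_j(u))$. Infinitely many units satisfy $\sigma_j(u)\leq1$ for all $j\leq m$, so these coefficients do not tend to $0$. By the Riemann--Lebesgue lemma, $F$ is not of class $\mathcal C^\ell$.
\end{proof}

\end{document}
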